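\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sC}{\mathsf C}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Eyring--Kramers Law for 2-D Stochastic Navier--Stokes Equations Driven by L\'evy Noises}
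\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the mean time that a two-dimensional viscous flow with small additive L\'evy noise takes to escape from a stable steady state over a saddle. It is $C\e^{\alpha}|\log\e|^{-\beta}e^{S_*/\e}$, and the normalized escape time is asymptotically exponential. The noise may be Gaussian or pure jump, and it may be degenerate. We assume no gradient structure, no formula for the invariant measure, no smoothness of the quasipotential, and no uniqueness or nondegeneracy of the optimal paths. When these paths are nondegenerate, $\alpha=\beta=0$ and $C$ is given by Fredholm determinants.
\end{abstract}

\noindent\textbf{AMS Subject Classification:} Primary 60H15; Secondary 60F10, 60G51, 35Q30.

\smallskip
\noindent\textbf{Key Words:} Eyring--Kramers law; Stochastic Navier--Stokes equations; Poisson random measures; Sharp large deviations; Metastability.

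\section{Introduction}

Let $D\subset\R^2$ be a bounded domain with smooth boundary. A fluid of viscosity $\nu>0$ which sticks to $\partial D$ and is stirred by a steady force $f$ obeys
\[
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla P=f,\qquad \nabla\cdot u=0,\qquad u|_{\partial D}=0 .
\]
Write $V$ for the divergence-free fields in $H^1_0(D;\R^2)$, with norm $\|u\|=|\nabla u|_{L^2}$, and $H$ for their closure in $L^2$, with norm $|\cdot|$. If $P_H$ is the orthogonal projection onto $H$, set $A=-\nu P_H\Delta$, $B(u,v)=P_H((u\cdot\nabla)v)$ and $B(u)=B(u,u)$. The equation becomes
\begin{equation}\label{NSE}
\frac{du^0}{dt}+Au^0+B(u^0)=f,\qquad u^0(0)=u_0\in H.
\end{equation}
We study its random perturbation
\begin{equation}\label{SNSE}
\begin{split}
&du^\e+(Au^\e+B(u^\e))\,dt=f\,dt+dL^\e,\qquad u^\e(0)=u_0,\\
&L^\e_t=\sqrt\e\,W_t+\e\int_0^t\!\int_{\mathbb X}G(y)\,\widetilde N^{\e^{-1}}(ds\,dy).
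\end{split}
\end{equation}
Here $W$ is a Wiener process in $H$ with covariance $Q$, and $\widetilde N^{\e^{-1}}$ is an independent compensated Poisson random measure with intensity $\e^{-1}ds\,\vartheta(dy)$, where $(\mathbb X,\vartheta)$ is a $\sigma$-finite measure space. Either part of the noise may be absent.

Over a bounded time interval $u^\e$ stays close to $u^0$. Over long intervals the noise eventually drives the flow out of a stable regime; such transitions are seen in simulations of two-dimensional flows \cite{BS}. The basic quantity is the lifetime of the regime,
\[
\tau^\e=\inf\{t\ge0:\ u^\e(t)\notin U\},
\]
where the open set $U$ contains a stable steady state and the saddles through which the flow can escape from it.

On the logarithmic scale the small noise theory is well developed. Large deviation principles with L\'evy noise were proved in \cite{XZ,ZZ,BPZ}. Dong, Xiong, Zhai and Zhang \cite{DXZZ} proved the moderate deviation principle, and Ganguly and Sundar \cite{GS} recently treated both regimes for a wide class of fluid models. For Gaussian noise, the Freidlin--Wentzell theory \cite{FW} of exit times and invariant measures was developed for the Navier--Stokes equations in \cite{BCF,BC,Mar}. Results of this type identify $\lim\e\log\EE\tau^\e$. They leave $\EE\tau^\e$ undetermined by an arbitrary factor $e^{o(1/\e)}$.

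For gradient diffusions the missing factor is given by the Eyring--Kramers law; see \cite{BEGK} and the survey \cite{Ber}. The law has been proved for gradient SPDEs \cite{BG,Bar,BDW} and for irreversible diffusions with an invariant measure of Gibbs form \cite{LMS,LM,LS}. These proofs use the explicit invariant measure, which is not available for \eqref{SNSE}. For general irreversible diffusions in finite dimension, prefactors were derived by formal asymptotics by Maier and Stein \cite{MS} and by Bouchet and Reygner \cite{BR}. The formula of \cite{BR} assumes a smooth quasipotential, although smoothness can fail at the saddle \cite{MS}. We know of no rigorous Eyring--Kramers law for the Navier--Stokes equations, even with Gaussian noise.

In this paper we prove such a law (Theorem \ref{main}). The hypotheses concern the deterministic dynamics in $U$, and they ask that the noise can reach the saddles and acts on their unstable directions. The noise is additive; we do not treat the multiplicative coefficients of \cite{DXZZ}.

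The proof works with the noise rather than with the generator. The stable manifold of a saddle, viewed as a function of the noise, gives an analytic functional with exponentially fading memory whose sign decides whether an attempted escape succeeds. We compute the probability of success by a Laplace method, and then show that successes form an asymptotically Poisson process. The Laplace method descends from Bahadur and Ranga Rao \cite{BRR}, Bolthausen \cite{Bol}, Ben Arous \cite{BA}, and Einmahl and Kuelbs \cite{EK}. Fredholm determinants for rare events of fluid equations at a fixed time are computed in \cite{STGS}. To cover degenerate optimal paths, we insert a Gaussian integral (the Hubbard--Stratonovich device), which reduces the problem to a finite-dimensional integral with an analytic phase.

Section 2 contains the general sharp large deviation result. In Section 3 we state and prove the Eyring--Kramers law, and then give examples. The letters $c,C$ denote positive constants which do not depend on $\e$ and may change between occurrences.

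\section{Preliminaries}

\subsection{Small L\'evy noise in a Hilbert space}

Let $E$ be a separable Hilbert space. Let $M$ be a centred L\'evy process in $E$ with Gaussian covariance $\mathsf Q$ and L\'evy measure $\mathsf m$ such that
\begin{equation}\label{v}
v(\lambda):=\operatorname{tr}\mathsf Q+\int_E|x|^2e^{\lambda|x|}\,\mathsf m(dx)<\infty\qquad\text{for all }\lambda\ge0 .
\end{equation}
The following inequality is proved by the argument of Pinelis \cite{Pin}.

\begin{lem}\label{exp}
Let $A_0\ge0$ be self-adjoint with an orthonormal eigenbasis ($A_0=0$ is allowed), and let $z(t)=\int_0^te^{-(t-s)A_0}d(\e M_{s/\e})$. For all $t,r,\lambda>0$,
\[
\PP\Big(\sup_{s\le t}|z(s)|\ge r\Big)\le2\exp\Big(-\frac{\lambda r-t\lambda^2v(\lambda)/2}{\e}\Big).
\]
\end{lem}
\begin{proof}
The smooth function $h(x)=\cosh(\lambda|x|/\e)$ satisfies $\|D^2h\|\le(\lambda/\e)^2h$, $h(x+\e x')\le e^{\lambda|x'|}h(x)$ and $\la Dh(x),A_0x\ra\ge0$. By It\^o's formula, $e^{-s\lambda^2v(\lambda)/(2\e)}h$ is a supermartingale along each Galerkin projection of $z$. Apply the maximal inequality and let the dimension tend to infinity.
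\end{proof}

Let $\xi_n$, $n\in\Z$, be independent copies of $\e M_{1/\e}$. The function $\Lambda(p)=\log\EE e^{\la p,M_1\ra}$ is entire and bounded on bounded sets. Let $I$ be its Legendre transform. By Cram\'er's theorem (see \cite{dA}), $I$ has compact level sets and $\xi_0$ satisfies the large deviation principle with speed $1/\e$ and rate function $I$. Since $\Lambda(p)\le C|p|^2$ for $|p|\le1$,
\begin{equation}\label{coerc}
I(x)\ge c\min(|x|,|x|^2).
\end{equation}

Let $\cX=c_0(\Z;E)$, with the supremum norm $\|\cdot\|_\infty$ and dual $\ell^1(\Z;E)$. Put
\[
S(\zeta)=\sum_nI(\zeta_n),\qquad \bL(p)=\sum_n\Lambda(p_n),\qquad T=\lfloor\e^{-1/2}\rfloor,\qquad \xi^{(j)}=(\xi_{j+n}1_{|n|\le T})_{n\in\Z}.
\]

We shall use the following consequence of Hironaka's resolution of singularities; see \cite[Chapter 7]{AGV}. There it is stated for smooth amplitudes. The leading coefficient is a positive distribution, and hence a measure.

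\begin{lem}\label{agv}
Let $\Psi\ge0$ be real analytic near $0\in\R^d$, with $\Psi(0)=0$. There are a rational $\alpha_0\ge0$ and an integer $\beta\ge0$ such that, on some neighbourhood of $0$, the measures $\e^{-\alpha_0}|\log\e|^{-\beta}e^{-\Psi(y)/\e}dy$ converge vaguely to a Radon measure. This measure is carried by $\{\Psi=0\}$, and its support contains $0$.
\end{lem}

\subsection{A General Sharp Large Deviation Result}

Let $\cO\subset\cX$ be open and $F:\cO\to\R$. We write $\partial_nF$ for the derivative with respect to the $n$th term.

\medskip
\noindent\textbf{Condition L:}
\begin{itemize}
\item[(L.1)] There is $\gamma>0$ such that $F$ extends holomorphically to a complex neighbourhood of each point of $\cO$, with $|\partial_nF|\le Ce^{-\gamma|n|}$ there.
\item[(L.2)] For each $\zeta\in\cO$, the infinitely divisible law on $\R$ with cumulant function $\mu\mapsto\bL(\mu DF(\zeta))$ has a Gaussian component or an infinite L\'evy measure.
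\item[(L.3)] $S_*:=\inf\{S(\zeta):\zeta\in\cO,\ F(\zeta)\ge0\}$ lies in $(0,\infty)$.
\end{itemize}
A point where this infimum is attained is called a \emph{minimizer}.

Let $\cW\supset\cX$ be the Hilbert space with norm $\|\delta\|_w^2=\sum_ne^{-\gamma|n|/2}|\delta_n|^2$. For $k\le3$, Cauchy's estimates give $|\partial_{n_1}\cdots\partial_{n_k}F|\le C\prod_ie^{-\gamma|n_i|/3}$. Hence, locally uniformly in $\zeta\in\cO$,
\begin{equation}\label{DF}
|D^kF(\zeta)(\delta^1,\dots,\delta^k)|\le C\|\delta^1\|_w\cdots\|\delta^k\|_w,\qquad k=1,2,3 .
\end{equation}

\begin{lem}\label{lagr}
Under Condition L, every minimizer $\zeta$ satisfies $F(\zeta)=0$ and $\zeta=D\bL(p)$, where $p=\mu DF(\zeta)$ and $\mu>0$ depends continuously on $\zeta$.
\end{lem}
\begin{proof}
Since $S(t\zeta)\le tS_*$ for $0<t<1$, we have $F(\zeta)=0$. Put $\ell=DF(\zeta)$, $h(\mu)=\bL(\mu\ell)$ and $\zeta^\mu=D\bL(\mu\ell)$. Then $S(\zeta^\mu)=\mu h'(\mu)-h(\mu)$. By (L.2) this increases strictly from $0$ to $\infty$, because $\mu xe^{\mu x}-e^{\mu x}+1$ increases in $\mu$ to a limit at least $1$ when $x\ne0$. Define $\mu$ by $S(\zeta^\mu)=S_*$. It is continuous in $\zeta$.

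Let $\mu'<\mu$. By convexity $S<S_*$ on the segment from $\zeta$ to $\zeta^{\mu'}$, except at $\zeta$. So $F<0$ on this segment near $\zeta$, and $\ell(\zeta^{\mu'})\le\ell(\zeta)$. Letting $\mu'\uparrow\mu$ gives
\[
S(\zeta)=\mu\ell(\zeta^\mu)-h(\mu)\le\mu\ell(\zeta)-\bL(\mu\ell)\le S(\zeta).
\]
Equality in Fenchel's inequality forces $\zeta=\zeta^\mu$.
\end{proof}

At a minimizer put $\sC=D^2\bL(p)$. This is the covariance of a centred Gaussian vector in $\cW$. Condition that vector on $\la p,\cdot\ra=0$, and let $\cG$ be the resulting Cameron--Martin space. The embedding $\cG\subset\cW$ is Hilbert--Schmidt. By \eqref{DF}, the form $\mu D^2F(\zeta)$ therefore defines a trace class operator $\sK$ on $\cG$. We write $\det'$ for the product of the nonzero eigenvalues.

\begin{thm}\label{laplace}
Assume Condition L and let $\zeta^0$ be a minimizer. There are $r>0$, $\alpha\in\mathbb Q$, an integer $\beta\ge0$, and a finite measure $\Theta$ on the set of minimizers with $\zeta^0\in\operatorname{supp}\Theta$, such that
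\begin{equation}\label{sharp}
\EE\big[\chi(\xi^{(0)});\,F(\xi^{(0)})>t_\e\big]=\Big(\int\chi\,d\Theta+o(1)\Big)\e^{-\alpha}|\log\e|^\beta e^{-S_*/\e}
\end{equation}
whenever $t_\e=o(\e)$ and $\chi$ is a Lipschitz function supported in the ball of radius $r$ about $\zeta^0$.

Suppose in addition that an injective $C^1$ curve $t\mapsto\zeta^t$ of minimizers passes through $\zeta^0$, with $\dot\zeta^0\neq0$. Then $\alpha\ge0$. If moreover $\ker(1-\sK)$ is one-dimensional at $\zeta^0$, then $\alpha=\beta=0$, the curve contains all minimizers near $\zeta^0$, and near $\zeta^0$
\begin{equation}\label{theta}
\Theta(dt)=\frac{\|\dot\zeta^t\|_{\cG}}{2\pi\la\sC p,p\ra^{1/2}}\,{\det}'(1-\sK)^{-1/2}\,dt .
\end{equation}
\end{thm}

\begin{proof}
We may assume $\chi\ge0$, and we write $\xi=\xi^{(0)}$. There are five steps.

\medskip
\noindent\textbf{Step 1. A finite-dimensional family of tilts.}
Let $\mu_0,p^0$ be given by Lemma \ref{lagr} at $\zeta^0$. Choose a ball $B_0\subset\cO$ about $\zeta^0$ of diameter less than $1$ in $\cW$, on which \eqref{DF} holds. Choose $K>0$ with
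\begin{equation}\label{K}
2\mu_0|D^2F(\zeta)(\delta,\delta)|\le\tfrac K2\|\delta\|_w^2,\qquad\zeta\in B_0 .
\end{equation}
Tilt the law of each $\xi_n$, $|n|\le T$, by the density $\exp((\la p_n,\xi_n\ra-\Lambda(p_n))/\e)$. The mean becomes $D\Lambda(p_n)$, the covariance becomes $\e D^2\Lambda(p_n)$, and $\mathsf m$ is replaced by $e^{\la p_n,x\ra}\mathsf m(dx)$. The centred tilted sequence has the law of $\e M^p_{1/\e}$ for a L\'evy process $M^p$ in $\cW$.

Let $\Pi$ be an orthogonal projection in $\cW$ which keeps finitely many coordinates of finitely many terms. By dominated convergence we can choose $\Pi$ so that the function \eqref{v} of $(1-\Pi)M^p$ satisfies
\begin{equation}\label{small}
v(8K)\le1/(16K)\qquad\text{for all }T\text{ and all }p\text{ with }\|p-p^0\|_\infty\le1 .
\end{equation}
Identify the range of $\Pi$ isometrically with $\R^d$ and put $R=\sqrt K\,\Pi$. For $y\in\R^d$ near $0$ consider the system
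\begin{equation}\label{sys}
\zeta=D\bL(p),\qquad p=\mu DF(\zeta)-R^*\big(R(\zeta-\zeta^0)-y\big),\qquad F(\zeta)=0
\end{equation}
for $(\zeta,\mu)\in\cX\times\R$. At $y=0$ it has the solution $(\zeta^0,\mu_0)$. The linearization there is the identity plus a compact operator, by (L.1) and the compactness of each $D^2\Lambda(p_n^0)$.

Suppose $(\zeta',\mu')$ is in its kernel. Then $DF\zeta'=0$ and $\zeta'=\sC q$, with $q=\mu_0D^2F\zeta'-R^*R\zeta'+\mu'DF$. By \eqref{K}, \eqref{small} and the Cauchy--Schwarz inequality,
\[
\la\sC q,q\ra=\mu_0D^2F(\zeta',\zeta')-|R\zeta'|^2\le\tfrac K2\|(1-\Pi)\sC q\|_w^2\le\tfrac1{32}\la\sC q,q\ra .
\]
So $\zeta'=0$, and then $\mu'=0$ by (L.2).

The implicit function theorem gives a locally unique solution $(\zeta_y,\mu_y,p_y)$, analytic in $y$. The terms of $p_y$ and $\zeta_y$ are $O(e^{-\gamma|n|})$. The function
\[
\Psi(y)=\la p_y,\zeta_y\ra-\bL(p_y)-S_*+\tfrac12|R(\zeta_y-\zeta^0)-y|^2
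\]
is analytic, and its first two terms add up to $S(\zeta_y)\ge S_*$. Hence $\Psi\ge0$, with equality exactly when $\zeta_y$ is a minimizer and $y=R(\zeta_y-\zeta^0)$. By Lemma \ref{lagr} and local uniqueness, every minimizer near $\zeta^0$ arises in this way.

Fix a closed ball $Y$ about $0$ inside the neighbourhood of Lemma \ref{agv}. Take it so small that $\zeta_y\in B_0$, $\mu_0/2\le\mu_y\le2\mu_0$ and $\|p_y-p^0\|_\infty\le1$ on $Y$. Then take $r$ less than the radius of $B_0$ and so small that $R(\zeta-\zeta^0)\in\frac12Y$ when $\|\zeta-\zeta^0\|_\infty\le r$.

\medskip
\noindent\textbf{Step 2. Change of measure.}
Uniformly for $\xi$ in the support of $\chi$,
\[
(2\pi\e)^{-d/2}\int_Ye^{-|R(\xi-\zeta^0)-y|^2/(2\e)}dy=1+o(1).
\]
Insert this into the left side of \eqref{sharp}. For each $y$, pass to the measure $\PP^y$ tilted by $p_y$, and put
\[
\delta=\e^{-1/2}(\xi-\zeta_y)1_{|n|\le T},\qquad\ell=DF(\zeta_y),\qquad Z=\e^{-1/2}\ell(\delta).
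\]
The terms with $|n|>T$ contribute errors $O(e^{-\gamma T})=o(\e)$. By \eqref{sys}, the terms of the exponent that are linear in $\delta$ add up to $-\mu_yZ$. So the left side of \eqref{sharp} equals
\begin{equation}\label{HS}
(1+o(1))(2\pi\e)^{-d/2}e^{-S_*/\e}\int_Y\Xi_\e(y)e^{-\Psi(y)/\e}dy,
\end{equation}
where
\[
\Xi_\e(y)=\EE^y\big[\chi(\xi)e^{-\mu_yZ-|R\delta|^2/2};\,F(\xi)>t_\e\big].
\]
On the support of $\chi$, Taylor's formula, \eqref{DF} and \eqref{K} give
\begin{equation}\label{taylor}
\begin{split}
F(\xi)/\e&=Z+\tfrac12D^2F(\zeta_y)(\delta,\delta)+O(\sqrt\e\|\delta\|_w^3)+o(1),\\
2\mu_y|F(\xi)/\e-Z|&\le\tfrac K2\|\delta\|_w^2+o(1).
\end{split}
\end{equation}

\medskip
\noindent\textbf{Step 3. A local limit theorem.}
We use Stone's Fourier method \cite{St}. Let $\e\to0$ and $y_\e\to y$ in $Y$, and let $\varpi_\e$ be $\e^{-1/2}$ times the law of $(Z,\delta)$ under $\PP^{y_\e}$. Put $\psi_\e(q)=-\log|\EE\exp(i\la q,M^{p}_1\ra)|$ with $p=p_{y_\e}$, and write $\ell_\e=DF(\zeta_{y_\e})$.

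An infinite L\'evy measure is not carried by a lattice, and tilting does not change null sets. The quotient $\psi_\e(s\ell_\e)/s^2$ extends continuously to $s=0$, is continuous in $y_\e$, and increases with $T$. So (L.2) and compactness give, for each $s_0$ and all small $\e$,
\begin{equation}\label{char}
\psi_\e(s\ell_\e)\ge c(s_0)s^2,\qquad|s|\le s_0 .
\end{equation}

Write $\delta=\delta'+\delta''$ with independent, identically distributed halves. By \eqref{char} and Esseen's concentration inequality, $\e^{-1/2}\ell_\e(\delta'')$ lies in any given unit interval with probability at most $C\sqrt\e$. Let $N$ be a continuous seminorm on $\cX$. If $N(\delta)\ge t$, then one of the halves has seminorm at least $t/2$. Conditioning on that half, we obtain
\begin{equation}\label{half}
\varpi_\e\big(k\le Z\le k+1,\ N(\delta)\ge t\big)\le C\,\PP^{y_\e}\big(N(\delta')\ge t/2\big),\qquad k\in\Z,\ t\ge0 .
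\end{equation}

Now put $\sC=D^2\bL(p_y)$ and $\sigma^2=\la\sC\ell,\ell\ra>0$. Let $\mathsf g$ be the centred Gaussian vector with covariance $\sC$, conditioned on $\ell(\mathsf g)=0$. Let $\phi$ be a Schwartz function whose Fourier transform has compact support, and let $q$ be a continuous linear functional on $\cW$. Then
\[
\int\phi(Z)e^{i\la q,\delta\ra}d\varpi_\e=\frac1{2\pi}\int\hat\phi(\sqrt\e\theta)\,\EE^{y_\e}e^{i\la\theta\ell_\e+q,\delta\ra}\,d\theta .
\]
The characteristic function converges to $\exp(-\frac12\la\sC(\theta\ell+q),\theta\ell+q\ra)$. On the domain of integration it is bounded by $Ce^{-c\theta^2}$, by \eqref{char} and the inequality $\psi_\e(q_1+q_2)\ge\frac12\psi_\e(q_1)-\psi_\e(q_2)$. So the integral converges to $(2\pi\sigma^2)^{-1/2}\int\phi\cdot\EE e^{i\la q,\mathsf g\ra}$.

Fix a strictly positive $\phi$ of this kind and apply the result to $\phi(Z)e^{isZ}$, $s\in\R$. This gives convergence of the characteristic functions of the finite measures $\phi(Z)\varpi_\e$. These measures are tight on $\R\times\cW$: use \eqref{half} and Chebyshev's inequality with $N=\|(1-\Pi')\cdot\|_w$, for $\Pi'=0$ and for finite rank projections $\Pi'\uparrow1$. Consequently
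\begin{equation}\label{llt}
\varpi_\e\longrightarrow(2\pi\sigma^2)^{-1/2}\,dZ\otimes\operatorname{Law}(\mathsf g)\quad\text{weakly on every strip }\{|Z|\le k\}.
\end{equation}

\medskip
\noindent\textbf{Step 4. Proof of \eqref{sharp}.}
Let $X=\|(1-\Pi)\delta\|_w$. Since $-Z=-|Z|+2Z_-$, the second line of \eqref{taylor} bounds the integrand of $\Xi_\e$ by
\[
Ce^{-\mu_0|Z|/2}\,e^{KX^2/2}\,1_{\{X\le\e^{-1/2}\}} .
\]
For $t\le\e^{-1/2}$ apply Lemma \ref{exp} with $\lambda=8K\sqrt\e\,t$. Together with \eqref{small} and \eqref{half}, it gives
\[
\varpi_\e(k\le Z\le k+1,\ X\ge t)\le Ce^{-2Kt^2}.
\]
So the integrand is bounded in $L^2(\varpi_\e)$, and the contribution of $\{|Z|>k\}$ tends to zero as $k\to\infty$, uniformly in $\e$. Also, for each $\eta>0$, the set $\{\sqrt\e\|\delta\|_\infty>\eta\}$ has mass at most $CTe^{-c/\e}$ in each strip, by \eqref{half}. We may therefore replace $\chi(\xi)$ by $\chi(\zeta_y)$. Using \eqref{taylor} and \eqref{llt}, and integrating in $Z$, we find
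\begin{equation}\label{amp}
\e^{-1/2}\Xi_\e(y_\e)\to\chi(\zeta_y)\,\mathsf c(y),\qquad
\mathsf c(y)=\frac{\EE\exp\big(\frac12\mu_yD^2F(\zeta_y)(\mathsf g,\mathsf g)-\frac12|R\mathsf g|^2\big)}{\sqrt{2\pi}\,\mu_y\sigma}>0 .
\end{equation}
This holds for all sequences $y_\e\to y$. Hence the convergence is uniform on $Y$ and the limit is continuous. The limit vanishes on $\partial Y\cap\{\Psi=0\}$ by the choice of $r$.

Now \eqref{HS} and Lemma \ref{agv} give \eqref{sharp} with $\alpha=(d-1)/2-\alpha_0$. The measure $\Theta$ is the image under $y\mapsto\zeta_y$ of $(2\pi)^{-d/2}\mathsf c$ times the limit measure of that lemma.

\medskip
\noindent\textbf{Step 5. Curves of minimizers.}
Under the additional hypothesis, $\Psi$ vanishes on the curve $y(t)=R(\zeta^t-\zeta^0)$. This curve is regular at $0$, since $\zeta_{y(t)}=\zeta^t$. On its $\sqrt\e$-neighbourhood $\Psi\le C\e$. So $\int_Ye^{-\Psi/\e}dy\ge c\e^{(d-1)/2}$, and $\alpha\ge0$.

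Differentiating \eqref{sys} gives $\nabla\Psi(y)=y-R(\zeta_y-\zeta^0)$. At a point of the curve put $\mathsf M=1-\sK$, restrict $R$ to $\cG$, and take adjoints in $\cG$. The estimate of Step 1 shows that $\mathsf M+R^*R$ is positive definite. A further differentiation, and the Gaussian integral in \eqref{amp}, give
\[
\partial_y\zeta_y=(\mathsf M+R^*R)^{-1}R^*,\qquad \nabla^2\Psi=1-R(\mathsf M+R^*R)^{-1}R^*,\qquad
\mathsf c=\frac{\det(\mathsf M+R^*R)^{-1/2}}{\sqrt{2\pi}\,\la\sC p,p\ra^{1/2}} .
\]
In particular $\mathsf M\ge0$, and $R$ maps $\ker\mathsf M$ isomorphically onto $\ker\nabla^2\Psi$.

Suppose that $\ker\mathsf M$ is spanned by a unit vector $e$. Then $\nabla^2\Psi$ is positive definite transversally to the curve. So the curve is locally the whole zero set of $\Psi$, and $\dot\zeta^t$ is parallel to $e$. Replace $\mathsf M$ by $\mathsf M_s=\mathsf M+s\,e\otimes e$ in the formula for the Hessian. The resulting matrix has determinant $\det\mathsf M_s/\det(\mathsf M_s+R^*R)$, and its smallest eigenvalue is $s|Re|^{-2}+O(s^2)$. Letting $s\to0$ yields
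\[
{\det}'\nabla^2\Psi=|Re|^2\,{\det}'\mathsf M/\det(\mathsf M+R^*R).
\]
Apply Laplace's method to \eqref{HS} in the $d-1$ transversal directions. Since arc length on the curve is $|Re|\,\|\dot\zeta^t\|_\cG\,dt$, we obtain $\alpha=\beta=0$ and \eqref{theta}.
\end{proof}

\section{The Eyring--Kramers Law}

We use the triple $V\subset H\subset V'$, with inner product $\la\cdot,\cdot\ra$ in $H$ and duality pairing $(\cdot,\cdot)$. Recall from \cite{Tem} that $B$ is a bounded bilinear map from divergence-free $L^4$ fields into $V'$, that $(B(u,v),v)=0$, and that $|u|_{L^4}^2\le C|u|\,\|u\|$. The linearized operator at $u$ is
\[
A_uy=Ay+B(u,y)+B(y,u).
\]
All results of this section, with the same proofs, hold for mean zero fields on a flat torus. There one may also add to the equation a term $c\cdot\nabla u$, which describes a constant mean velocity $c\in\R^2$.

\medskip
\noindent\textbf{Condition A:} $f\in V'$, $\operatorname{tr}Q<\infty$, and $G:\mathbb X\to H$ satisfies $\int|G|^2e^{\lambda|G|}d\vartheta<\infty$ for all $\lambda\ge0$.

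\medskip
For additive noise, the last requirement follows from Conditions A and B of \cite{DXZZ}. Put
\[
\cH(p)=\tfrac12\la Qp,p\ra+\int_{\mathbb X}\big(e^{\la p,G\ra}-1-\la p,G\ra\big)d\vartheta,\qquad
\mathcal L(g)=\sup_{p\in H}\{\la p,g\ra-\cH(p)\}.
\]
Let $U\subset H$ be a bounded open set containing stationary solutions $a,b_1,\dots,b_k$ of \eqref{NSE}. A \emph{path} is a solution on $\R$ of
\[
\varphi'+A\varphi+B(\varphi)=f+g,\qquad\varphi(-\infty)=a,
\]
with a control $g\in L^1_{\rm loc}(\R;H)$. Its \emph{action} is $\int_\R\mathcal L(g(t))dt$. A \emph{connection} is a path which converges to some $b_i$ as $t\to+\infty$. Let $S_*$ be the infimum of the actions of connections. An \emph{instanton} is a connection of action $S_*$. Finally, $W^s$ is the set of initial data whose solution of \eqref{NSE} converges to some $b_i$.

\medskip
\noindent\textbf{Condition B:}
\begin{itemize}
\item[(B.1)] The spectrum of $-A_a$ lies in the open left half-plane. So does that of each $-A_{b_i}$, apart from one algebraically simple eigenvalue $\lambda_i>0$. Its right and left eigenvectors are denoted by $e_i,e_i^*$, with $\la e_i,e_i^*\ra=1$.
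\item[(B.2)] Every solution of \eqref{NSE} which stays in $\overline U$ converges to one of $a,b_1,\dots,b_k$. The branch of the unstable manifold of $b_i$ tangent to $-e_i$ stays in $U$ and converges to $a$. The other branch leaves $\overline U$.
\item[(B.3)] $S_*<\infty$, and a path of action at most $S_*$ cannot leave $U$ without meeting $W^s$.
\item[(B.4)] $\la Qe_i^*,e_i^*\ra+\int\la e_i^*,G\ra^2d\vartheta>0$ for each $i$.
\end{itemize}
Thus $a$ is a sink, the $b_i$ are saddles, and the cheapest way out of $U$ leads over a saddle. Examples are given in Subsection \ref{examples}.

We next describe the constant in the law. Let $\varphi$ be an instanton. Proposition \ref{struct} shows that its control is $g=D\cH(p)$ for a unique solution $p\in H^1(\R;H)\cap L^2(\R;V)$ of $p'=A_\varphi^*p$. Put $\Sigma(t)=D^2\cH(p(t))$. For $h\in L^2(\R;H)$ orthogonal to $\Sigma^{1/2}p$, the equation $y'+A_\varphi y=\Sigma^{1/2}h$ has a unique solution $y_h$ vanishing at $\pm\infty$. The quadratic form
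\begin{equation}\label{Kphi}
\la\sK_\varphi h,h\ra_{L^2}=-2\int_\R\big(B(y_h(t)),p(t)\big)\,dt
\end{equation}
defines a self-adjoint trace class operator on this orthogonal complement. Time translation gives $\Sigma^{1/2}p'\in\ker(1-\sK_\varphi)$. We call $\varphi$ \emph{nondegenerate} if this vector spans the kernel.

\begin{thm}\label{main}
Assume Conditions A and B. Let $u_0$ be such that $u^0$ stays in $U$ and converges to $a$.

{\rm(i)} There are $c_*\in(0,\infty)$, a rational $\alpha\ge0$ and an integer $\beta\ge0$, all independent of $u_0$, such that
\[
\EE\tau^\e=(1+o(1))\,c_*^{-1}\,\e^{\alpha}\,|\log\e|^{-\beta}\,e^{S_*/\e}\qquad\text{as }\e\to0 .
\]
Moreover $\tau^\e/\EE\tau^\e$ converges in distribution, and with all moments, to the exponential law of mean one.

{\rm(ii)} Suppose that all instantons are nondegenerate. Then there are finitely many of them up to time translation, $\alpha=\beta=0$, and
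\begin{equation}\label{EK}
c_*=\frac1{2\pi}\sum_\varphi\left(\frac{\int_\R\la\Sigma p',p'\ra\,dt}{\int_\R\la\Sigma p,p\ra\,dt}\right)^{1/2}{\det}'(1-\sK_\varphi)^{-1/2}.
\end{equation}
\end{thm}
\begin{proof}
Proposition \ref{rate} constructs events whose probability $k_\e$ is asymptotic to $c_*\e^{-\alpha}|\log\e|^\beta e^{-S_*/\e}$, and it identifies the constants in case (ii). Proposition \ref{law} shows that $k_\e\tau^\e$ converges to the exponential law with all moments.
\end{proof}

\begin{rem}
As a check, evaluate \eqref{EK} for the scalar equation $dx=(x^2-1)dt+\sqrt\e\,dW$. Here $\varphi=\tanh t$ and $p=2\operatorname{sech}^2t$, so the quotient of integrals is $4/5$. The eigenvalues of $\sK_\varphi$ are $4/((l-1)(l+2))$, $l\ge2$, so $\det'(1-\sK_\varphi)=1/5$. This gives $c_*=1/\pi$, which is Kramers' constant.
\end{rem}

Conditions A and B are in force in Subsections \ref{disc}--\ref{ratesec}.

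\subsection{Reduction to discrete time}\label{disc}

Take $E=H^{1/4}(0,1;D(A^{1/4}))\times H$. The first factor embeds in $L^4((0,1)\times D)$. Define $J_s:H\to E$, $s\in[0,1]$, by
\[
J_sh=\big((1_{t\ge s}e^{-(t-s)A}h)_{t\in[0,1]},\ e^{-(1-s)A}h\big).
\]
These operators are uniformly bounded. Indeed, the Fourier coefficients of $1_{t\ge s}e^{-\lambda(t-s)}$ are at most $2|\lambda+2\pi il|^{-1}$, and $\lambda^{1/2}\sum_l(1+|l|)^{1/2}(\lambda^2+l^2)^{-1}$ is bounded over the spectrum of $A$. By interpolation, $g\mapsto\int_0^1J_sg(s)ds$ is also bounded from $L^2(0,1;V')$ to $E$. For a control $g$ on $\R$, put $(Jg)_n=\int_0^1J_sg(n+s)ds$. The map $J$ is injective.

Extend $L^\e$ to a two-sided process and let $\xi_n=\int_0^1J_s\,dL^\e_{n+s}$. Then $\xi_n=(z_n,z_n(1))$, where $z_n$ is the stochastic convolution started at time $n$. These variables are of the form considered in Section 2, with $\Lambda(p)=\int_0^1\cH(J_s^*p)ds$. Moreover
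\[
I(\zeta)=\min\Big\{\int_0^1\mathcal L(g)\,ds:\ \int_0^1J_sg(s)\,ds=\zeta\Big\}.
\]
To see this, note that the right side is convex and has Legendre transform $\Lambda$. It is lower semicontinuous because $\mathcal L$ is superlinear, so that level sets of the action are weakly compact in $L^1(0,1;H)$. Thus the action of $g$ is $S(Jg)$.

For $x\in H$ and $\xi=(z,z_1)\in E$, let $w$ solve
\[
w'+Aw+B(w+z)=f,\qquad w(0)=x,
\]
and put $\Phi(x,\xi)=w(1)+z_1$. The solution of \eqref{SNSE} equals $w+z_n$ on $[n,n+1]$, with $x=u^\e(n)$. In particular $u^\e(n+1)=\Phi(u^\e(n),\xi_n)$.

\begin{lem}\label{Phi}
The map $(x,\xi)\mapsto w\in C([0,1];H)$ is real analytic, and Lipschitz on bounded sets. The map $\Phi(\cdot,0)$ sends bounded sets to relatively compact sets.
\end{lem}
\begin{proof}
The estimate $|(B(w+z),w)|\le C|w+z|_{L^4}|z|_{L^4}\|w\|$ and Gronwall's lemma give a solution in $L^2(0,1;V)\cap H^1(0,1;V')$, bounded on bounded sets of data. The same energy estimate applies to differences and to the linearized equation, whose coefficients lie in $L^4((0,1)\times D)$. This gives uniqueness, the Lipschitz bound and the invertibility of the linearization. The equation is polynomial, so the implicit function theorem gives analyticity.

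For $z=0$ and bounded initial data, the Aubin--Lions lemma gives a subsequence of solutions which converges in $H$ at some time before $1$. It then converges at time $1$.
\end{proof}

To follow solutions between integer times we use the stronger norm
\[
\|\xi\|_*=|\xi|_E+\sup_{t\le1}|z(t)|.
\]
Let $\cK=\{I\le S_*+1\}$. The corresponding controls are uniformly integrable, so their convolutions with $e^{-tA}$ are relatively compact in $C([0,1];H)$; see \cite[Proposition 5.4]{RZ}. Hence $\cK$ is compact for $\|\cdot\|_*$.

We call $\xi\in E$ \emph{$\rho$-tame} if its $\|\cdot\|_*$-distance from $\cK$ is at most $\rho$. By compactness, if $\rho$ is small and a $\rho$-tame $\xi$ is close in $E$ to a point of $\cK$, then it is close to that point for $\|\cdot\|_*$. The two solutions are then uniformly close on $[0,1]$. We use this below without further mention.

We call a sequence $\xi$ \emph{$\rho$-regular} on an interval $\mathcal J\subset\Z$ if there is $\zeta$, supported in $\mathcal J$, with
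\[
S(\zeta)\le S_*+\rho,\qquad\sup_{n\in\mathcal J}\|\xi_n-\zeta_n\|_*\le\rho .
\]

\begin{lem}\label{reg}
Let $\rho\in(0,1)$ and $\zeta\in\cK$. For small $\e$,
\begin{gather*}
\PP(\|\xi_0-\zeta\|_*\le\rho)\ge e^{-(I(\zeta)+\rho)/\e},\\
\PP(\xi\text{ is not $\rho$-regular on }[-2T,2T])\le e^{-(S_*+\rho/2)/\e}.
\end{gather*}
\end{lem}
\begin{proof}
We first show that, for small $\rho_\zeta>0$,
\begin{equation}\label{upgrade}
\PP\big(|\xi_0-\zeta|_E\le\rho_\zeta,\ \|\xi_0-\zeta\|_*>\rho\big)\le e^{-(S_*+2)/\e}.
\end{equation}
By Lemma \ref{exp}, outside an event of this probability three bounds hold. The process $z_0$ is bounded by a constant. Its projection on sufficiently high Stokes modes is bounded by $\rho/20$. The oscillation of $L^\e$ on each interval of a sufficiently fine partition of $[0,1]$ is at most $\rho/20$. Then $z_0$ oscillates by at most $\rho/4$ on each interval. Since the first component of $\zeta$ is continuous, closeness in $L^2(0,1;H)$ now implies $\|\xi_0-\zeta\|_*\le\rho$. This proves \eqref{upgrade}, and the first assertion follows from Cram\'er's theorem.

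Choose $\theta<1$ with $\theta(S_*+\rho)>S_*+\rho/2$. Decrease $\rho_\zeta$ so that $\PP(|\xi_0-\zeta|_E\le\rho_\zeta)\le e^{-\theta I(\zeta)/\e}$ for small $\e$. Cover $\cK$ by finitely many of these open balls. The complement of their union has probability at most $e^{-(S_*+1)/\e}$. There are at most $C^T$ sequences of $4T+1$ centres. By independence, the second probability is at most
\[
CTe^{-(S_*+1)/\e}+C^Te^{-\theta(S_*+\rho)/\e}.
\]
Since $T=o(1/\e)$, the claim follows.
\end{proof}

\subsection{The escape functional}

We first describe the dynamics near the stationary solutions.

\medskip
\emph{The sink.} By (B.1) there are a ball $B_a$ about $a$, in an equivalent norm, and $\kappa_0>0$ such that $\Phi(\cdot,\xi)$ is a strict contraction of $B_a$ into itself whenever $|\xi|_E\le2\kappa_0$. The same holds in the complexified spaces. We take $B_a$ and $\kappa_0$ so small that, for such noises which are also $\rho$-tame with $\rho$ small, the solution stays in $U$ and away from the saddles.

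Every $\zeta\in\cX$ drives a unique orbit $x_n(\zeta)$ which tends to $a$ as $n\to-\infty$. We identify paths of finite action with their sequences $\zeta=Jg$. A connection has $|\zeta_n|_E>2\kappa_0$ for some $n$, so $S_*>0$.

\medskip
\emph{A saddle.} Take $b_i$ as the origin and write $x=x^ue_i+x^s$, where $x^u=\la e_i^*,x\ra$. Write $\Phi(x,\xi)=\mathsf Lx+\mathsf N(x,\xi)$ with $\mathsf L=\exp(-A_{b_i})$. The small orbits $(x_n)_{n\ge0}$ with prescribed $x_0^s$ are the fixed points of the Lyapunov--Perron equation
\begin{equation}\label{LP}
x_n=\mathsf L^nx_0^s+\sum_{0\le m<n}\mathsf L^{n-1-m}\mathsf N^s(x_m,\xi_m)-\sum_{m\ge n}e^{\lambda_i(n-1-m)}\mathsf N^u(x_m,\xi_m)e_i .
\end{equation}
For small real or complex data, the right side is a contraction for $\sup_n|x_n|$. It is also a contraction for $\sup_ne^{-\gamma n}|x_n|$ with small $\gamma>0$. It preserves sequences tending to zero when $\xi_n\to0$.

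Let $\Gamma(x,\xi)$ be $x^u$ minus the unstable coordinate, at time $0$, of the fixed point with $x_0^s=x^s$. Suppose $|x|\le\delta_0$ and $\sup_{n\ge0}|\xi_n|_E\le\delta_0$, with $\delta_0$ small. Then the following hold.

\begin{itemize}
\item[(S.1)] $\Gamma$ is holomorphic and $|\partial_n\Gamma|\le Ce^{-\gamma n}$. If $\Gamma=0$ and $\xi_n\to0$, the orbit of $x$ converges to $b_i$.
\item[(S.2)] Let $\Gamma\ne0$ and let the $\xi_n$ be $\rho$-tame, with $\rho$ small. Within $C(1+|\log|\Gamma||)$ steps, the solution leaves $\overline U$ if $\Gamma>0$, and enters $B_a$ without leaving $U$ if $\Gamma<0$.
\item[(S.3)] Each $\partial_n\Gamma$ is a positive multiple of a functional which tends, uniformly as $\delta_0\to0$, to $\ell_i:=\la e_i^*,\partial_\xi\Phi(b_i,0)\,\cdot\ra$.
\end{itemize}

Property (S.1) follows from the two contraction estimates.

For (S.2), the difference between the orbit of $x$ and the fixed point starts as $\Gamma e_i$. In an adapted norm it stays in the cone $|x^s|\le|x^u|$, keeps its sign, and grows geometrically until it reaches a fixed small size. Meanwhile the distance of the orbit from the local unstable manifold remains $O(\delta_0)$, because $\Phi(\cdot,0)$ contracts this distance. The solution then follows the corresponding branch for a bounded time, and (B.2) applies.

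For (S.3), note that $\partial_n\Gamma$ does not depend on $x^u$, so we may assume $\Gamma=0$. The function $\Gamma(\Phi(x,\xi_0),(\xi_{n+1})_{n\ge0})$ vanishes on $\{\Gamma=0\}$. Its differential there is a multiple of $d\Gamma$, and evaluation on $e_i$ shows that the factor is close to $e^{\lambda_i}$. By iteration, $\partial_n\Gamma$ is a positive multiple of $D_x\Gamma(x_{n+1},\cdot)\,\partial_\xi\Phi(x_n,\xi_n)$, which is close to $\ell_i$.

\begin{lem}\label{Flem}
Let $\mathcal C\subset\cX$ be a nonempty compact set of instantons which converge uniformly to their saddles. There is a function $F$ on a neighbourhood $\cO$ of $\mathcal C$ with the following properties.

{\rm(a)} $F$ satisfies Condition L with the present $S_*$. Its minimizers are the instantons in $\cO$. For large $n$, the variable $\partial_nF(\zeta)\xi_n$ has positive variance.

{\rm(b)} Suppose that the paths of $\mathcal C$ lie in $U$, and let $\rho$ and $\e$ be small. Let $\xi\in\cO$ have $\rho$-tame terms, and let $u$ be a solution driven by $\xi$ with $u(m)\in B_a$ for some integer $m\in[-T,-T/2]$. If $F(\xi)>\e^2$, then $u$ leaves $U$ before time $C|\log\e|$. If $F(\xi)<-\e^2$, then $u$ stays in $U$ after time $m$, and $u(n)\in B_a$ for $n\ge C|\log\e|$.
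\end{lem}
\begin{proof}
Choose $n_1$ large and $\cO$ small, so that for $\zeta\in\cO$ the terms with $|n|\ge n_1$ are smaller than $\min(\kappa_0,\delta_0)$, and $x_{n_1}(\zeta)$ is within $\delta_0/2$ of a saddle. Using the function $\Gamma$ of that saddle, put
\[
F(\zeta)=\Gamma\big(x_{n_1}(\zeta),(\zeta_{n_1+n})_{n\ge0}\big).
\]
Property (L.1) follows from the contraction at $a$, Lemma \ref{Phi} and (S.1).

We have $\ell_iJ_sh=e^{\lambda_i(1-s)}\la e_i^*,h\ra$. By (B.4), either $\la\mathsf Q\ell_i,\ell_i\ra>0$, or there is a bounded set of positive $\mathsf m$-measure on which $|\ell_i|\ge c$. By (S.3), in the first case each $\partial_nF$ with $n\ge n_1$ has a Gaussian part. In the second case each of them contributes at least a fixed mass to the L\'evy measure in (L.2). This proves (L.2) and the assertion about variances.

Let $S(\zeta)\le S_*$. If $F(\zeta)=0$, then $\zeta$ is a connection. If $F(\zeta)>0$, its path leaves $U$ and so meets $W^s$, by (B.3). Switching off the control at that moment gives a connection. In both cases $S(\zeta)\ge S_*$. Since $F=0$ on $\mathcal C$, (L.3) holds, and minimizers are instantons by Lemma \ref{lagr}.

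Conversely, suppose that an instanton in $\cO$ has $F\ne0$. If $F>0$, it is a minimizer, contrary to Lemma \ref{lagr}. If $F<0$, it returns to $a$ by (S.2), which is also impossible. This proves (a).

In (b), contraction in $B_a$ gives $|u(n_1)-x_{n_1}(\xi)|\le Ce^{-cT}=o(\e^2)$. Up to time $n_1$ the solution is near $a$ or near a path of $\mathcal C$, so it is in $U$. The claim follows from (S.2).
\end{proof}

\begin{lem}\label{never}
A path of action at most $S_*$ never meets $W^s$. In particular, it stays in $U$.
\end{lem}
\begin{proof}
Otherwise, switching off the control gives an instanton with $\zeta_n=0$ for large $n$. Apply Lemma \ref{Flem}(a) with $\mathcal C=\{\zeta\}$, and then Lemma \ref{lagr}. We obtain $D\Lambda(\mu\partial_nF)=0$ for large $n$. But $\la D\Lambda(q),q\ra>0$ whenever $\la q,\xi_0\ra$ has positive variance.
\end{proof}

\subsection{Localization near the instantons}

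\begin{lem}\label{return}
For every $\rho_1>0$ there are $\rho>0$ and $n_0$ with the following property. Suppose that $\xi$ is $\rho$-regular on $[m,m+n_0]$ and that a solution $u$ driven by $\xi$ stays in $U$ on this interval. Then $u(n)$ is within $\rho_1$ of $\{a,b_1,\dots,b_k\}$ for some integer $n\in(m,m+n_0]$.

Moreover, every path of action at most $S_*$ either converges to $a$ or is an instanton.
\end{lem}
\begin{proof}
By \eqref{coerc} and the compactness of $\cK$, for each $\eta>0$ a sequence with $S\le S_*+1$ has a bounded number of terms with $\|\zeta_n\|_*>\eta$. If the first claim failed, there would be longer and longer intervals on which the noise tends to zero, while the solution stays in $U$ and avoids the $\rho_1$-neighbourhood of the stationary points at integer times. By Lemma \ref{Phi}, after one step a subsequence converges to a solution of \eqref{NSE}. This solution contradicts (B.2).

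A path of action at most $S_*$ stays in $U$ by Lemma \ref{never}. So it comes arbitrarily close to a stationary point at arbitrarily late times. If this point is $a$, the path converges to $a$. If it is a saddle, then $\Gamma>0$ is impossible, $\Gamma<0$ leads to $a$, and $\Gamma=0$ gives a connection.
\end{proof}

Let $\cM\subset\cX$ be the set of instantons. Call a time \emph{$\rho$-critical} for a solution if at that time the solution is outside $U$ or within $\rho$ of a saddle.

\begin{lem}\label{local}
For every $r>0$ there is $\rho_1>0$ with the following property. Suppose that $\xi$ is $\rho_1$-regular on an interval $\mathcal J$. Suppose that a solution driven by $\xi$ is within $\rho_1$ of $a$ at some $m\in\mathcal J$, and has a later $\rho_1$-critical time not exceeding $\sup\mathcal J$. Then $\operatorname{dist}_\cX(\xi1_{\mathcal J},\cM)<r$.

Moreover, the set $\cM_*=\{\zeta\in\cM:|\zeta_0|_E\ge\kappa_0/2\}$ is nonempty and compact, and its paths converge uniformly to their saddles.
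\end{lem}
\begin{proof}
Consider a sequence of such situations, indexed by $l$, with $\rho_1\to0$. Let $\zeta^l$ be the sequences given by regularity. We show that, after shifts, a subsequence of $\zeta^l$ converges in $\cX$ to an instanton.

Between $m_l$ and the critical time there is a first index with $|\xi^l_n|_E>2\kappa_0$. Shift it to $0$. Along a subsequence, $\zeta^l_n1_{n\ge m_l}\to\zeta_n$ for each $n$. We have $S(\zeta)\le S_*$ and $I(\zeta_0)\ge c_0$, where $c_0>0$ comes from \eqref{coerc}. By the contraction at $a$ and Lemma \ref{Phi}, the solutions converge after $m_l$, locally uniformly, to the path of $\zeta$.

Suppose this path returns to $a$. By Lemma \ref{never} it stays in $U$ and avoids the saddles, so the critical times tend to infinity. We can then choose $m_l'\to\infty$, before the critical times, such that $u^l(m_l')\to a$. The action left after $m'_l$ is at most $S_*-c_0+o(1)$. Repeat the argument from $m_l'$. Each new limit has action less than $S_*$, so it returns to $a$ by Lemma \ref{return}, and each uses action at least $c_0$. This cannot continue indefinitely.

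Hence $\zeta$ is an instanton. Since $S(\zeta^l)\le S(\zeta)+o(1)$, lower semicontinuity shows that the action of $\zeta^l$ before $m_l$ tends to zero, and that its action outside a large fixed interval is small. By \eqref{coerc}, $\zeta^l\to\zeta$ in $\cX$. This proves the first claim.

The argument applies to a minimizing sequence of connections, so $\cM_*\neq\emptyset$. It also applies to any sequence in $\cM_*$. In that case the shifts are bounded, because $|\zeta^l_0|_E\ge\kappa_0/2$. So $\cM_*$ is compact.

Finally, instantons near a given one have $F=0$, by Lemma \ref{Flem}(a). Their tails are therefore fixed points of \eqref{LP}, which depend continuously on the data in the space of sequences tending to zero. Compactness gives the uniform convergence.
\end{proof}

\subsection{The escape rate}\label{ratesec}

\begin{prop}\label{struct}
Let $\varphi$ be an instanton with control $g$. Then $g=D\cH(p)$ for a unique solution $p\in H^1(\R;H)\cap L^2(\R;V)$ of $p'=A_\varphi^*p$. The translates $\zeta^t=J(g(\cdot+t))$ form an injective $C^1$ curve in $\cM$ with nonzero derivative. The operators $\sK$ of Theorem \ref{laplace} and $\sK_\varphi$ of \eqref{Kphi} have the same nonzero eigenvalues, with multiplicities. The density in \eqref{theta} equals the contribution of $\varphi$ to \eqref{EK}.
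\end{prop}
\begin{proof}
Take $F$ from Lemma \ref{Flem}, and let $(p_n)=\mu DF(Jg)$ be given by Lemma \ref{lagr}. Put $p(n+s)=J_s^*p_n$. Then
\[
\mu DF(Jg)Jh=\int_\R(h,p)\,dt,
\]
and the norm of $p$ in $L^2(n,n+1;V)$ decays exponentially. Since $D\Lambda(p_n)=\int_0^1J_sD\cH(J_s^*p_n)ds$ and $J$ is injective, $g=D\cH(p)$.

For a control near $g$, follow its path up to time $n_1$, subtract $Fe_i$, and continue. By the definition of $F$, the resulting function tends to $b_i$ and depends analytically on the control. Its derivative $y$ in a direction $h$ solves $y'+A_\varphi y=h$, vanishes at $\pm\infty$, and jumps by $-(DF\,Jh)e_i$ at time $n_1$. No other multiple of $e_i$ can serve as this jump, because the linearized solution starting from $e_i$ at time $n_1$ grows. Thus $y'+A_\varphi y=h$ has a continuous solution vanishing at $\pm\infty$ if and only if $\int(h,p)dt=0$. Such a solution is unique, by the contraction at $a$.

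Taking $y$ with compact support shows that $p'=A_\varphi^*p$. We have
\[
|A_\varphi^*p-Ap|\le C|\varphi|_{L^4}\|p\|^{1/2}|Ap|^{1/2}.
\]
So the energy estimate in $V$ shows that $p$ is bounded and $p'\in L^2(\R;H)$. Hence $g\in H^1(\R;H)$, and $g\neq0$. This gives the assertions about $\zeta^t$.

Any other solution of the adjoint equation in this class annihilates every compactly supported $h$ with $\int(h,p)dt=0$. So it is a multiple of $p$. The multiple is determined by $g$, because $s\mapsto\int\la D\cH(sp),p\ra dt$ is strictly increasing.

Now let $\int(h,p)dt=0$. The second derivative in the direction $h$ solves the linearized equation with right side $-2B(y)$, and it jumps by $-D^2F(Jh,Jh)e_i$. By the uniqueness of the jump,
\[
\mu D^2F(Jh,Jh)=-2\int_\R(B(y),p)\,dt .
\]
Finally, $\sC=J\Sigma J^*$. So $h\mapsto J\Sigma^{1/2}h$ maps the orthogonal complement of $\Sigma^{1/2}p$ onto $\cG$, isometrically modulo $\ker\Sigma^{1/2}$. It carries $\sK_\varphi$ to $\sK$, and $\Sigma^{1/2}p'$ to $\dot\zeta$. The denominator in \eqref{theta} is $2\pi(\int\la\Sigma p,p\ra dt)^{1/2}$.
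\end{proof}

We now define the events which record an escape. Apply Lemma \ref{Flem} to $\mathcal C=\cM_*$. Cover $\cM_*$ by finitely many balls given by Theorem \ref{laplace}. Take Lipschitz functions $\chi_l\ge0$ supported in these balls and positive at their centres, such that $\chi=\sum_l\chi_l$ equals $1$ on the $r$-neighbourhood of $\cM_*$, for some $r<\kappa_0/2$.

Let $\omega_\e=\e^{-\alpha}|\log\e|^\beta e^{-S_*/\e}$ be the asymptotically largest of the corresponding scales. By Proposition \ref{struct} and Theorem \ref{laplace}, $\alpha\ge0$. For every $t_\e=o(\e)$,
\begin{equation}\label{weak}
\omega_\e^{-1}\chi(\zeta)\,\PP\big(\xi^{(0)}\in d\zeta,\ F(\xi^{(0)})>t_\e\big)\longrightarrow\Theta_*(d\zeta)\quad\text{weakly}.
\end{equation}
Here $\Theta_*$ is a finite measure on $\cM$ which does not depend on $t_\e$. Its support contains a point $\zeta^*\in\cM_*$.

Choose $\kappa\in(\kappa_0,3\kappa_0/2)$ such that $\Theta_*(|\zeta_n|_E=\kappa)=0$ for all $n$. Choose a small $\rho_1$ by Lemma \ref{local}, and then $\rho\le\rho_1$ and $n_0$ by Lemma \ref{return}. By compactness there is $n_*$ such that $|\zeta_n|_E<\kappa_0/2$ for $\zeta\in\cM_*$ and $|n|>n_*$. Put
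\begin{align*}
\cN&=\{\zeta\in\cX:\ \operatorname{dist}(\zeta,\cM_*)<r,\ |\zeta_0|_E>\kappa,\ |\zeta_n|_E\le\kappa\text{ for }n<0\},\\
\Omega_j&=\{\xi^{(j)}\in\cN,\ F(\xi^{(j)})>\e^2\},\\
\Omega_j'&=\{\xi^{(j)}\in\cN,\ |F(\xi^{(j)})|\le\e^2\}\cup\{\xi\text{ is not $\rho$-regular on }[j-2T,j+2T]\}.
\end{align*}
The threshold $\kappa$ assigns a single starting time $j$ to each attempted escape.

\begin{prop}\label{rate}
Let $k_\e=\PP(\Omega_0)$ and $c_*=\Theta_*(\cN)$. Then $c_*>0$, $k_\e\sim c_*\omega_\e$ and $\PP(\Omega_0')=o(k_\e)$. If all instantons are nondegenerate, the conclusions of Theorem \ref{main}{\rm(ii)} hold for these constants.
\end{prop}
\begin{proof}
An instanton in $\overline\cN$ belongs to $\cM_*$. It is interior to $\cN$ unless $|\zeta_n|_E=\kappa$ for some $n$. So $\Theta_*(\partial\cN)=0$. Using \eqref{weak} with $t_\e=\e^2$ and $t_\e=-2\e^2$, and Lemma \ref{reg}, we obtain $k_\e=(c_*+o(1))\omega_\e$ and $\PP(\Omega'_0)=o(\omega_\e)$.

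To prove $c_*>0$, consider the event
\[
\|\xi^{(0)}-\zeta^*\|_\infty<r,\qquad F(\xi^{(0)})>\e^2,\qquad|\xi_n|_E<r/2\ \text{ for }T<|n|\le T+n_* .
\]
By \eqref{weak} and independence, its probability is at least $c\omega_\e$. On this event the first $j\ge-T$ with $|\xi_j|_E>\kappa$ satisfies $|j|\le n_*$ and $\xi^{(j)}\in\cN$. Suppose that $\Omega_j'$ does not occur. By Lemma \ref{Flem}(b), the solution started from $a$ at time $-\lfloor3T/4\rfloor$ leaves $U$ by time $C|\log\e|$. The same lemma then excludes $F(\xi^{(j)})<-\e^2$, so $\Omega_j$ occurs. Therefore
\[
c\omega_\e\le(2n_*+1)\big(k_\e+o(\omega_\e)\big),
\]
and $c_*>0$.

If all instantons are nondegenerate, Theorem \ref{laplace} shows that $\alpha=\beta=0$ and that near each instanton $\cM$ consists of its translates. By compactness there are finitely many orbits under translation. For each $t$, exactly one integer shift of $\zeta^t$ belongs to $\cN$. So $\{t:\zeta^t\in\cN\}$ has Lebesgue measure one. Formula \eqref{EK} follows from \eqref{theta} and Proposition \ref{struct}.
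\end{proof}

\begin{prop}\label{law}
For $u_0$ as in Theorem \ref{main}, $k_\e\tau^\e$ converges to the exponential law of mean one, in distribution and with all moments.
\end{prop}
\begin{proof}
\textbf{Step 1. Poisson approximation.}
Let $\hat\jmath=\min\{j\ge2T:\Omega_j\text{ occurs}\}$. The event $\Omega_i$ is independent of the family $\{\Omega_j:|i-j|>2T\}$. If $0<|i-j|\le T$, then $\Omega_i\cap\Omega_j=\emptyset$ by the definition of $\cN$. If $|i-j|>T$, then
\[
\PP(\Omega_i\cap\Omega_j)\le k_\e\PP(|\xi_j|_E>\kappa)\le k_\e e^{-c/\e}.
\]
The Chen--Stein bound \cite[Theorem 1]{AGG} gives
\[
\big|\PP(\hat\jmath\ge2T+n)-e^{-nk_\e}\big|\le Cnk_\e T(k_\e+e^{-c/\e}).
\]
Hence $k_\e\hat\jmath$ converges in distribution to the exponential law.

\medskip
\noindent\textbf{Step 2. Comparison of $\tau^\e$ and $\hat\jmath$.}
Fix $t>0$ and put $n_\e=\lfloor t/k_\e\rfloor$. Call an integer $m<\tau^\e$ a \emph{return} if $|u^\e(m)-a|\le\rho_1$. With probability tending to one, the following hold:
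\begin{itemize}
\item the noise on $[0,4T]$ is so small that $\hat\jmath>4T$ and every integer in $[T,4T]$ is a return;
\item none of the events $\Omega_j'$, $2T\le j\le2n_\e$, occurs.
\end{itemize}
This is true for the given $u_0$, and uniformly for $|u_0-a|\le\rho_1$. We work on this event.

Let $m\in[4T,n_\e]$ be a return with $m<\hat\jmath-n_0-n_*$. Suppose that consecutive returns in $[T,m]$ are at most $T/4$ apart. We claim that there is another return within $T/4$ steps.

By Lemma \ref{return}, within $n_0$ steps there is a return or a $\rho_1$-critical time. In the second case $|\xi_n|_E>2\kappa_0$ for some $n\in[m,m+n_0]$. By Lemma \ref{local}, the noise on $[m-2T,m+2T]$ is within $r$ of an instanton. Let $j$ be the first index of this interval with $|\xi_j|_E>\kappa$. Then $|j-m|\le n_0+n_*$ and $\xi^{(j)}\in\cN$.

Neither $\Omega_j$ nor $\Omega_j'$ occurs, so $F(\xi^{(j)})<-\e^2$. There is a return in $[j-T,j-T/2]$. By Lemma \ref{Flem}(b), the solution stays in $U$ up to time $j+T$, and lies in $B_a$ at the integer times in $[j+C|\log\e|,j+T]$. Lemma \ref{return} now gives a return, and the claim is proved.

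By induction, returns occur with gaps at most $T/4$ until time $n_\e\wedge(\hat\jmath-n_0-n_*)$. If $\hat\jmath\le n_\e$, there is a return in $[\hat\jmath-T,\hat\jmath-T/2]$, and Lemma \ref{Flem}(b) gives $\tau^\e\le\hat\jmath+T$. Thus
\[
|\tau^\e\wedge n_\e-\hat\jmath\wedge n_\e|\le T .
\]
Since $Tk_\e\to0$, the convergence in distribution follows. It is uniform for $|u_0-a|\le\rho_1$.

\medskip
\noindent\textbf{Step 3. Moments.}
From any $x\in H$, a control of finite duration and action less than $S_*/8$ leads either out of $\overline U$ or into the open ball of radius $\rho_1$ about $a$. By (B.2) the zero control does this, unless the solution converges to a saddle $b_i$. In that case, apply $\zeta=D\Lambda(\mu\ell_i)$ for one step at a late time, with $\mu>0$ small. By (S.3) and (B.4), this makes $\Gamma>0$, and (S.2) applies.

Uniformly in $u_0\in U$, with high probability $u^\e(1)$ is close to the compact set $\overline{\Phi(U,0)}$. A finite covering and Lemma \ref{reg} give $n_2$ with the following property. From any point of $U$, with probability at least $e^{-S_*/(4\e)}$, there is an exit or a return within $n_2$ steps.

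By the Markov property, an exit or a return occurs before time $e^{S_*/(2\e)}=o(1/k_\e)$ with probability tending to one, uniformly on $U$. Combining this with Step 2, for small $\e$ we have
\[
\sup_{u_0\in U}\PP\big(\tau^\e>\lceil2/k_\e\rceil\big)\le\tfrac12 .
\]
Iterating, we see that $k_\e\tau^\e$ has exponential tails, uniformly in $\e$. So all its moments converge.
\end{proof}

\subsection{Examples}\label{examples}

\emph{Bistable flows.} Suppose that every solution of \eqref{NSE} converges to one of two linearly stable states $a,a'$, or to one of finitely many saddles as in (B.1). Suppose that the two unstable branches of each saddle lead to $a$ and $a'$, that (B.4) holds, and that $S_*<\infty$. Then Condition B holds for
\[
U=\{x:\ |x|<R,\ |x-a'|>r\},
\]
with $R$ large and $r$ small. Indeed, the energy inequality and $|g|\le C+\mathcal L(g)$ bound all paths of action at most $S_*$. A path going from one open basin to the other must meet $W^s$. In this case Theorem \ref{main} describes the transition from $a$ to $a'$.

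The next result requires only local information.

\begin{prop}\label{fold}
Assume Condition A. Let $u_c$ be a stationary solution for a force $f_c$. Suppose that $0$ is an algebraically simple eigenvalue of $-A_{u_c}$, with right and left eigenvectors $e,e^*$, and that the rest of the spectrum lies in the open left half-plane. Suppose that $(B(e),e^*)\ne0$ and that {\rm(B.4)} holds for $e^*$. Normalize $\la e,e^*\ra=1$ and $(B(e),e^*)=-1$. Then Condition B holds for $f=f_c-\eta e$ and all small $\eta>0$, with $k=1$ and $U$ a small ball about $u_c$.
\end{prop}
\begin{proof}
Near $u_c$ there is an exponentially attracting one-dimensional centre manifold \cite[Chapter 6]{Hen}, on which
\[
x'=x^2-\eta+O(|x|^3+\eta|x|+\eta^2).
\]
This gives a sink $a$ and a saddle $b_1$ satisfying (B.1), (B.2) and (B.4). It also gives a smaller closed ball $U'$, independent of $\eta$, each of whose points is of one of three kinds: its solution stays in $U$ and tends to $a$, or tends to $b_1$, or leaves $\overline U$. The points of the first and third kinds form disjoint relatively open sets.

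Consider paths which leave $U'$ and whose actions tend to zero with $\eta$. Shift their first exit times to $0$. By Lemma \ref{Phi}, a subsequence converges to a solution for $\eta=0$ which lies in $U'$ at all negative times. Such a solution lies on the outgoing half of the centre manifold. Hence, for small $\eta$, the exit point is of the third kind. By connectedness the path has already met $W^s$.

Now apply, starting at $a$, the constant control $g=D\cH(C_0\eta e^*)$. For large $C_0$ we have $\la g,e^*\ra\ge2\eta$, while $\mathcal L(g)=O(\eta^2)$. The reduced equation shows that the solution leaves $U'$ in time $O(\eta^{-1/2})$. By the preceding paragraph it meets $W^s$, so $S_*=O(\eta^{3/2})$. Applying that paragraph to all paths of action at most $S_*$ gives (B.3).
\end{proof}

\begin{rem}
Such points $u_c$ exist on the torus. By \cite{MeS,Yud,MM}, on a sufficiently elongated torus the Kolmogorov flow loses stability supercritically. The bifurcating stationary solutions form a circle of translates in the $x_1$ direction, and they are linearly stable apart from the simple zero eigenvalue due to translation.

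Add a mean velocity $(\eta c,0)$ and a force $\eta f_1$. The circle persists as an attracting invariant curve \cite[Chapter 9]{Hen}. Its reduced equation is $\theta'=\eta(c+\la f_1,e^*(\theta)\ra)+O(\eta^2)$, where $e^*(\theta)$ is the translated left null vector. This vector depends on $x_1$, so a suitable Fourier mode $f_1$ gives $\la f_1,e^*(\theta)\ra=\sin j\theta$ with $j\ne0$. For small $\eta$ and some $c$ near $1$, the reduced field has a nondegenerate double zero, which is a point $u_c$ as in Proposition \ref{fold}. Theorem \ref{main} therefore applies to nearby forces, for every noise that satisfies Condition A and has injective covariance.

In a domain with no-slip walls we do not exhibit a particular force. There, Condition B remains a hypothesis, which Proposition \ref{fold} reduces to properties of a single steady state.
\end{rem}

\end{document}
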